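\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{prop}[Th]{Proposition}
\newtheorem{cor}[Th]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfw}{\mathsf w}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Dimers in a Gamma environment: surface tension and limit shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the quenched surface tension of the dimer model on the square lattice with independent Gamma weights, for all slopes and all values of the parameters. The slope is an exit average of an explicit diffusion in a half-plane, which replaces the Brownian motion of the model with constant weights. As a consequence we find the limit shape and the arctic curve of the Gamma-disordered Aztec diamond of Duits and Van Peski. We also show that the disorder changes the exponent of the liquid--frozen transition from $3/2$ to $2$.

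The proof rests on a sum rule. The primitive of the product of two discrete holomorphic functions gives a lower bound on the areas of the holes of the amoeba in terms of the entropy of the weights. Convexity gives an upper bound, and for Gamma weights the two bounds meet.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf Dimer model.}
A dimer covering of the square lattice, or equivalently a domino tiling, is encoded by its height function. One wants to know where this function lies on average and how it fluctuates. For constant weights the first question was answered by the arctic circle theorem \cite{JPS} and by the variational principle of Cohn, Kenyon and Propp \cite{CKP}. The rescaled height function minimizes the integral of an explicit convex function $\sigma$ of its slope, the \emph{surface tension}. Kenyon, Okounkov and Sheffield \cite{KOS} found $\sigma$ for all periodic weights and showed that $\det D^2\sigma=\pi^2$ away from finitely many slopes. This equation underlies the description of limit shapes in \cite{KO07,KP}.

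The fluctuations are given by the Gaussian Free Field. This was proved by Kenyon \cite{Ken} for Temperleyan domains, by Russkikh \cite{Rus} for piecewise Temperleyan domains, and recently by Huang \cite{Hua} for lozenge tilings of a large class of polygons. The convergence of double-dimer loops to $\mathrm{CLE}(4)$ has also been announced in several geometries \cite{OAI,Li}.

\bigskip
\noindent{\bf Random weights.}
Dimers with independent random weights are expected to belong to another universality class, the glassy phase of Cardy and Ostlund \cite{CO,TD}. Random weights that are constant along rows are treated in \cite{BPZ,MT}. Duits and Van Peski \cite{DVP} introduced a model with two-dimensional disorder, made of Gamma variables, which is preserved by domino shuffling. They computed the free energy of the Aztec diamond and studied the four points where the arctic curve should touch its sides.

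To our knowledge, neither the surface tension nor a non-trivial limit shape has been computed for a dimer model with i.i.d.\ weights at positive temperature. In the language of polymers, the problem is to find the free energy of non-intersecting paths at positive density. For a single path it is solved in \cite{Sep}. The many-path problem for the log-gamma polymer is discussed by Johnston and O'Connell \cite{JO}, and continuum versions are treated in the physics literature \cite{Kar,BLD}. In this paper we solve it for the model of \cite{DVP}.

Put black vertices at $\Z^2$ and white vertices at $\Z^2+(\frac12,\frac12)$. The four edges leaving a black vertex $n$ are called NE, SE, SW and NW. Fix $\alpha,\beta>0$. The NE edge has weight $a_n\sim\Gamma(\alpha,1)$, the SE edge has weight $b_n\sim\Gamma(\beta,1)$, all these variables are independent, and the other two edges have weight $1$. The \emph{slope} $s=(s_1,s_2)\in[0,1]^2$ consists of the proportions of dimers pointing east (NE or SE) and north (NE or NW). The four frozen slopes are
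\[
e_1=(0,1),\qquad e_2=(1,1),\qquad e_3=(1,0),\qquad e_4=(0,0).
\]
Let $Z_L(B)$ be the partition function of the torus with $L\times L$ black vertices in the field $B\in\R^2$, which multiplies the weights of eastward edges by $e^{B_1}$ and those of northward edges by $e^{B_2}$. The free energy $f$ and the surface tension $\sigma$ are defined by
\begin{equation}\label{deff}
f(B)=\lim_{L\to\infty}L^{-2}\log Z_L(B)=\max_{s\in[0,1]^2}\big(s\cdot B-\sigma(s)\big).
\end{equation}
The limit holds in probability and $\sigma$ is convex, see Proposition~\ref{var}.

\bigskip
\noindent{\bf Main results.}
On the half-plane $\HH=\{(x,v):v>0\}$ define
\begin{equation}\label{defTP}
\Theta(x,v)=\frac1\pi\im\int_0^\infty\frac{du}{u+\pi v\coth\pi u-ix},\quad
\Psi(x,v)=\lim_{U\to\infty}\Big(\log U-\re\int_0^U\frac{\coth(\pi u)\,du}{u+\pi v\coth\pi u-ix}\Big).
\end{equation}
They play the roles of the argument and the log-modulus of $x+i\pi v$. As $v\to0$ they tend to $\frac12\operatorname{sgn}x$ and $\psi(|x|)$, where $\psi=\Gamma'/\Gamma$. Put
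\begin{equation}\label{defsB}
\begin{aligned}
s(x,v)&=\big(\Theta(x+\alpha,v)-\Theta(x-\beta,v),\ \tfrac12-\Theta(x,v)\big),\\
B(x,v)&=\big(-\Psi(x,v),\ \Psi(x-\beta,v)-\Psi(x+\alpha,v)\big).
\end{aligned}
\end{equation}

\begin{Th}\label{main}
For all $\alpha,\beta>0$, the map $s$ is a real-analytic diffeomorphism of $\HH$ onto $(0,1)^2$, and
\[
\nabla\sigma\big(s(x,v)\big)=B(x,v).
\]
Together with $\sigma(0,0)=0$, this determines the surface tension.
\end{Th}

The formula has a probabilistic reading. Divide the real line into the intervals
\[
I_1=(-\infty,-\alpha),\qquad I_2=(-\alpha,0),\qquad I_3=(0,\beta),\qquad I_4=(\beta,\infty).
\]
Let $\omega_j(x,v)$ be the probability that the diffusion with generator $\frac12\partial_v^2+\frac12(\pi^2+1/v)\partial_x^2$, started at $(x,v)$, leaves $\HH$ through $I_j$. Then $s=\sum_j\omega_je_j$. If the term $1/v$ is dropped, the $\omega_j$ become harmonic measures and one recovers the formula for constant weights. All the effect of the disorder is in this one term.

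\begin{cor}\label{cor}
The function $\sigma$ is real-analytic on $(0,1)^2$, and $\det D^2\sigma=\pi^2+1/v$ at the point $s(x,v)$. For $x\in I_j$ the point $B(x,0)$ lies on the boundary of the frozen phase $\partial\sigma(e_j)$. As $v\to0$, the excess free energy $f(B)-(e_j\cdot B-\sigma(e_j))$ at $B=B(x,v)$ is comparable to the square of the distance from $B$ to this phase.
\end{cor}

For constant weights the corresponding exponent is $3/2$. The value $2$ was predicted by Kardar and Nelson \cite{KN}.

The Aztec diamond of size $n$ has black vertices $(i,j)$ with $0\le i\le n$, $1\le j\le n$, and white vertices $(i-\frac12,j+\frac12)$ with $1\le i\le n$, $0\le j\le n$. We rescale it to the unit square, with coordinates $X=(X_1,X_2)$. The height function $h_n$ is defined in Section~\ref{sec:height}. Its four possible facets are the planes
\[
\ell_1=1-\tfrac12(X_1+X_2),\qquad \ell_2=\tfrac12(X_2-X_1),\qquad \ell_3=\tfrac12(X_1+X_2),\qquad \ell_4=\tfrac12(X_1-X_2).
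\]
Let $\tau(x)=\operatorname{sgn}(x)\psi'(|x|)$ and
\[
P_X(x,v)=\sum_{j=1}^4\ell_j(X)\,\omega_j(x,v),\qquad
g_X(x)=X_1\tau(x)-(1-X_2)\tau(x+\alpha)-X_2\tau(x-\beta).
\]

\begin{Th}\label{aztec}
Let $\cL$ be the set of $X\in(0,1)^2$ for which $g_X$ has no real zero. It is non-empty, open and convex. For $X\in\cL$ the function $P_X$ has exactly one critical point in $\HH$; let $h^*(X)$ be its critical value. For $X\in(0,1)^2\setminus\cL$ the zeros of $g_X$ lie in a single interval $I_j$; let $h^*(X)=\ell_j(X)$. Then
\[
\sup_X\big|n^{-1}h_n(nX)-h^*(X)\big|\longrightarrow0\qquad\text{in probability as }n\to\infty.
\]
The arctic curve $\partial\cL\cap(0,1)^2$ is the envelope of the lines $\{X:g_X(x)=0\}$, $x\in\R\setminus\{-\alpha,0,\beta\}$.
\end{Th}

For instance, letting $x\to0$ shows that the arctic curve touches the side $X_1=0$ at height $\psi'(\alpha)/(\psi'(\alpha)+\psi'(\beta))$. This agrees with the turning point found in \cite{DVP}. Our results concern the law of large numbers only. We prove nothing about the $\log^2$ fluctuations predicted in \cite{TD}.

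The proof of Theorem~\ref{main} compares two inequalities. Periodic weights define a Harnack curve, and the excess $\det D^2\sigma-\pi^2$ is the limiting density of the areas of the holes of its amoeba. These areas are action variables for the integrable system of Goncharov and Kenyon \cite{GK}. Hence a law with given entropy cannot make them too small, which bounds $\int\log(\det D^2\sigma-\pi^2)$ from below. On the other hand, the boundary values of $\sigma$ and the annealed bound give an upper bound for the same integral, with equality only for the function in Theorem~\ref{main}. The two bounds coincide.

Several ingredients come from earlier work. The symplectic property of the spectral transform was proved by George and Inchiostro \cite{GI} for the hexagonal lattice. We derive the volume estimate that we need on the square lattice from Russkikh's primitive of the product of two discrete holomorphic functions \cite[Section 3.2]{Rus}. Sum rules that relate an entropy to spectral data go back to Killip and Simon \cite{KS}; see \cite{GNR} for a proof by large deviations and \cite{Spo} for the thermal Toda chain, a one-dimensional relative of our problem. The description of a limit shape as an envelope of planes follows Kenyon and Prause \cite{KP}.

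\bigskip
\noindent{\bf Organization of the paper.}
Section~\ref{S2} contains the variational principle and the facts about spectral curves that we quote. The entropy inequality is proved in Section~\ref{S3}. Section~\ref{S4} is devoted to the functions $\Theta$ and $\Psi$. We prove Theorem~\ref{main} and Corollary~\ref{cor} in Section~\ref{S5}, and Theorem~\ref{aztec} in Section~\ref{S6}. Constants may depend on $\alpha$ and $\beta$.

\section{Definitions and basic facts}\label{S2}

\subsection{Height function and slope}\label{sec:height}
The height function is defined on faces. When a dual path crosses an edge whose black end is on its left, the height increases by $\frac34$ if the edge is a dimer and decreases by $\frac14$ otherwise. The slope of a macroscopic height function $\phi$ is therefore
\[
s[\phi]=\big(\tfrac12+\partial_2\phi,\ \tfrac12-\partial_1\phi\big).
\]
In particular $s[\ell_j]=e_j$. A Lipschitz function $\phi$ is called \emph{admissible} if $s[\phi]\in[0,1]^2$ almost everywhere.

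On the Aztec diamond we set the height to zero at the corner $(0,0)$. After rescaling, the lowest and highest height functions tend to $\max(\ell_2,\ell_4)$ and $\min(\ell_1,\ell_3)$. These two functions agree on the boundary of the unit square, and we call their common values the \emph{Aztec boundary values}.

\subsection{The variational principle}
Note that $\E\log a_n=\psi(\alpha)$ and $\E\log b_n=\psi(\beta)$. The next proposition is an adaptation of \cite{CKP} to random weights.

\begin{prop}\label{var}
There is a continuous convex function $\sigma$ on $[0,1]^2$ for which \eqref{deff} holds. It is linear on each side of the square, and
\begin{equation}\label{bv}
\sigma(e_1)=\sigma(e_4)=0,\qquad\sigma(e_2)=-\psi(\alpha),\qquad\sigma(e_3)=-\psi(\beta).
\end{equation}
If $\int\sigma(s[\phi])\,dX$ has a unique minimizer among admissible functions with the Aztec boundary values, then $n^{-1}h_n(n\,\cdot)$ converges to it uniformly in probability.
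\end{prop}

\begin{proof}
The logarithm of the total weight of any fixed set of configurations is $1$-Lipschitz in each log-weight. By the Efron--Stein inequality its variance is $O(n^2)$ in a region of size $n$, so it is enough to study expectations.

Let $D$ be a convex polygon and $\phi$ an admissible function. Let $Z_n(D,\phi,\eps)$ be the total weight of the height functions on $nD$ that are within $\eps n$ of $n\phi(\cdot/n)$. Let $F^+(D,\phi)$ and $F^-(D,\phi)$ be the limits as $\eps\to0$ of the upper and lower limits of $n^{-2}\E\log Z_n$. Both are upper semicontinuous in $\phi$, and $F^+$ is subadditive in $D$.

Suppose that $\phi$ is linear with slope $s\in(0,1)^2$. We may then prescribe the boundary values to be those of any one of the height functions counted by $Z_n$. Indeed, clip an arbitrary such function between the lowest and highest extensions of the prescribed values. This changes it only in a boundary layer of width $O(\eps n)$, and so changes $\E\log Z_n$ by $O(\eps n^2)$. With prescribed boundary values the partition functions are supermultiplicative. Tiling a large polygon by squares gives $F^+=F^-=-\sigma(s)|D|$ for some function $\sigma$. Likewise $F^\pm=-\int_D\sigma(s[\phi])$ for piecewise linear $\phi$ with slopes in $(0,1)^2$. Applying upper semicontinuity to sawtooth functions shows that $\sigma$ is convex.

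Now let $s$ tend to a point on the boundary of $[0,1]^2$. The number of height functions counted is $e^{o(n^2)}$, see \cite{CKP}. Two of the four types of dimers have vanishing density, so the slope determines the densities of the other two. The maximum of $e^{o(n^2)}$ sums of $O(n^2)$ independent centered variables with exponential tails is $o(n^2)$. Hence $\sigma$ extends continuously, with the stated boundary values. It follows that $F^\pm=-\int_D\sigma(s[\phi])$ for every admissible $\phi$. The upper bound comes from Rademacher's theorem and subadditivity, and the lower bound from piecewise linear approximation and upper semicontinuity.

Admissible functions form a compact set modulo constants. This gives the upper bounds for the torus, where we also use Jensen's inequality, and for any closed set of profiles in the Aztec diamond. The lower bound for the torus follows by prescribing periodic boundary values. For the Aztec diamond, replace $\phi$ by $(1-t)\phi+t\phi_0$ with $\phi_0=\frac12(X_1+X_2)-X_1X_2$. In the open square this function lies strictly between $\max(\ell_2,\ell_4)$ and $\min(\ell_1,\ell_3)$. So clipping between the extreme height functions affects only a boundary layer, whose area tends to $0$ with $\eps$. Finally let $t\to0$.
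\end{proof}

Let $\sigma^0$ be the surface tension for the constant weights $a_n=\alpha$, $b_n=\beta$. Jensen's inequality $\E\log Z_L\le\log\E Z_L$ gives $\sigma\ge\sigma^0$. A covering of the torus is determined, up to $2^L$ choices, by its eastward dimers, so $\sigma^0\ge-Cs_1\log(e/s_1)$. Convexity and \eqref{bv} give $\sigma\le Cs_1$. Hence
\begin{equation}\label{ann}
-Cs_1^{3/4}\le\sigma^0(s)\le\sigma(s)\le Cs_1 .
\end{equation}

\subsection{Kasteleyn operator and spectral curve}
Consider arbitrary positive weights of period $L$, and write $N=L^2$. Let $K$ be the weighted adjacency operator from functions on black vertices to functions on white vertices, with a minus sign on SE edges. We call a function $F$ on black vertices \emph{discrete holomorphic} if $KF=0$, and a function $G$ on white vertices discrete holomorphic if $GK=0$.

Let $K(z,w)$ be the restriction of $K$ to functions that are multiplied by $z$ and $w$ under the translations by $(L,0)$ and $(0,L)$. Up to a monomial factor, $P(z,w)=\det K(z,w)$ is a polynomial with Newton polygon $[0,L]^2$. Its coefficient of $z^{m_1}w^{m_2}$ is, up to sign, the total weight of the coverings of the torus with slope $m/L$. The \emph{Ronkin function} $R(y)$ is the average of $\log|P|$ over $\{|z|=e^{y_1},|w|=e^{y_2}\}$. By Mahler's inequality,
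\begin{equation}\label{mahler}
|R(LB)-\log Z_L(B)|\le2L\log2 .
\end{equation}

The \emph{face weight} $Y_f$ is the alternating sum of the log-weights around the face $f$. Let $\mathcal C$ be the closure of $\{P=0\}$ in $\mathbb P^1\times\mathbb P^1$. We use the following facts for \emph{generic} positive weights, that is, outside a proper algebraic subset.
\begin{enumerate}
\item[(S1)] The curve $\mathcal C$ is a smooth Harnack curve of genus $g=(L-1)^2$. Its amoeba has one hole for each interior lattice point $m$ of $[0,L]^2$. The hole is bounded by the image of a real oval $O_m$, and we denote its area by $A_m$. On the interior of the Newton polygon, the Monge--Amp\`ere measure of the Legendre transform of $R$ is $\pi^2\,\mathrm{Leb}+\sum_mA_m\delta_m$. See \cite{KOS,MR}.
\item[(S2)] The curve has $4L$ distinct points outside $(\mathbb C^*)^2$, one for each zigzag path, given by the alternating products of weights along these paths. At each point $\sfp$ of the curve in $(\mathbb C^*)^2$ the kernel of $K(z,w)$ is spanned by a single function $F_\sfp$. For a fixed black vertex $\sfb_0$, the zeros of $F_\sfp(\sfb_0)$ are simple and consist of one point $\gamma_m$ on each oval $O_m$. See \cite{KO06,GK,BCT}.
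\item[(S3)] The curve, the labelling of its $4L$ boundary points and the points $\gamma_m$ determine the weights up to gauge \cite{Fock,GGK}. The Abel map is injective on $\prod_mO_m$, see \cite{KO06}.
\end{enumerate}
The areas $A_m$ depend only on the face weights.

\section{The primitive of a product and the areas of the holes}\label{S3}

\subsection{A deformation of the weights}
If $F$ and $G$ are discrete holomorphic, then $G(\sfw)K(\sfw,\sfb)F(\sfb)$ is a divergence-free flow on the edges. As in \cite[Section 3.2]{Rus}, it has a \emph{primitive} $H$. This is a function on faces whose increment across each edge equals the flow. We write $H(e)$ for the average of $H$ over the two faces adjacent to an edge, and $H(\sfb)$, $H(\sfw)$ for its averages over the four faces adjacent to a vertex.

\begin{lemma}\label{darboux}
Let $F_0$, $F$ and $G$ be discrete holomorphic, and let $H_0$ and $H$ be primitives of $GF_0$ and $GF$. For an edge $e=(\sfw,\sfb)$ put
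\[
\dot K(e)=K(e)\big(2H_0(e)-H_0(\sfb)-H_0(\sfw)\big),\qquad\dot F(\sfb)=F_0(\sfb)H(\sfb).
\]
Then $K\dot F+\dot KF=0$.
\end{lemma}

\begin{proof}
Around a black vertex the increments of $H$ and $H_0$ are proportional, so
\[
F_0(\sfb)\big(H(\sfb)-H(e)\big)=F(\sfb)\big(H_0(\sfb)-H_0(e)\big).
\]
Around a white vertex $\sfw$ the increments of $HH_0$ sum to zero. This gives
\[
\sum_{e\ni\sfw}K(e)F_0(\sfb)H(e)=-\sum_{e\ni\sfw}K(e)F(\sfb)H_0(e)=-\sum_{e\ni\sfw}K(e)F(\sfb)\big(H_0(e)-H_0(\sfw)\big).
\]
If $G(\sfw)=0$, all three sums vanish. Multiply the first identity by $K(e)$, sum over $e\ni\sfw$, and add the second.
\end{proof}

The vertex terms in $\dot K$ do not affect the face weights. So these change with velocity
\begin{equation}\label{Ydot}
\dot Y=\cP H_0,\qquad(\cP H)(f)=\sum_{f'\sim f}\pm H(f'),
\end{equation}
where the sign is that of the common edge in $Y_f$. The operator $\cP$ is skew-symmetric. There are two faces per black vertex. On the Fourier mode $(k_1,k_2)$ the operator $\cP$ is an off-diagonal $2\times2$ matrix whose entries have modulus $d_1d_2$, where $d_j=|1-e^{ik_j}|$.

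\subsection{The volume estimate}
Our weights are not generic, because all westward edges have weight $1$. We therefore give the NW edges in column $i$ a weight $c_i$. Every gauge class has a representative of this form, so almost every $(a,b,c)$ is generic.

For fixed $c$, regard $(\log a,\log b)$ as a point of $\R^{2N}$. Let $\mathcal X\subset\R^{2N}$ be the span of the Fourier modes with $k_1\ne0$ and $k_2\ne0$. It has dimension $2g$, and we call its translates \emph{leaves}. The zigzag weights, and the coefficients of $P$ on the boundary of the Newton polygon, are constant on each leaf.

\begin{prop}\label{vol}
For almost every $c$ and almost every leaf, and for every Borel set $E\subset\R^g$, the part of the leaf where $(A_m)\in E$ has volume at most $4L^{L-1}\operatorname{vol}(E)$.
\end{prop}

\begin{proof}
Let $\eta_m$ be the holomorphic differentials on $\mathcal C$ with $\oint_{O_{m'}}\eta_m=\delta_{mm'}$. Define the angles
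\[
t_m=\sum_{m'}\int_{o_{m'}}^{\gamma_{m'}}\eta_m\in\R/\Z ,
\]
where $o_{m'}\in O_{m'}$ is the point at which $|z|$ is largest. We claim that the vector field $\dot Y=\cP\nabla A_m$, taken along the leaf, preserves the curve and satisfies $\dot t_{m'}=\pm\delta_{mm'}$.

Fix a generic point $\sfq\in O_m$. Take $F_0=F_\sfq$, and let $G$ span the left kernel of $K(z_\sfq,w_\sfq)$. The flow $GKF_0$ is periodic, hence so is $\dot K$. Take $F=F_\sfp$ with $\sfp\neq\sfq$. The flow $GKF$ has multipliers $(z_\sfp/z_\sfq,w_\sfp/w_\sfq)\ne(1,1)$, so it has a unique primitive $H$ with the same multipliers. This primitive is holomorphic in $\sfp$. If $z_\sfp\ne z_\sfq$, it is given by
\begin{equation}\label{Hform}
H(f)=\frac{\text{increment along a dual path from $f$ to $f+(L,0)$}}{z_\sfp/z_\sfq-1},
\end{equation}
and there is a similar formula with $w$. By Lemma~\ref{darboux} the deformation $\dot K$ preserves $\mathcal C$ to first order, and $\dot F$ is the variation of the kernel.

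Consider the meromorphic function $\vartheta(\sfp)=\dot F(\sfb_0)/F_\sfp(\sfb_0)$ on $\mathcal C$. The zeros of $F_\sfp(\sfb_0)$ move with velocities given by $\eta(\dot\gamma_{m'})=-\operatorname{Res}_{\gamma_{m'}}(\vartheta\eta)$, for any holomorphic differential $\eta$. By \eqref{Hform}, $\vartheta$ has a simple pole at $\sfq$. Its residue in the coordinate $\log z$ is $\pm W$, where $W=G\,(w\partial_wK)F_0$ is the flux of $GKF_0$ through a horizontal period.

Let us check that $\vartheta$ has no other poles. Consider the boundary point attached to a horizontal zigzag path. There $z$ is finite and non-zero. The limit of the projectivized values of $F_\sfp$ on the row of $\sfb_0$ is a rational function of the weights. Translating the weights along the row permutes its coordinates cyclically, up to a factor $z$, so none of them vanishes identically. Hence, for generic weights, all values of $F_\sfp$ on this row are comparable near the boundary point. In \eqref{Hform} choose a face adjacent to $\sfb_0$ and a path crossing only edges whose black ends lie in this row. Then $\vartheta$ is seen to be bounded. Vertical zigzag paths are treated in the same way.

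The residue theorem now gives
\[
\frac{d\log z}{W}\,\sum_{m'}\eta(\dot\gamma_{m'})=\pm\eta\qquad\text{at the point }\sfq.
\]
On the other hand, first-order perturbation theory shows that $G(\sfw)K(e)F_0(\sfb)/W$ is the derivative of $-\log w$ with respect to the log-weight of $e$, at fixed $z$. Since $A_m=\pm\oint_{O_m}\log|w|\,d\log z$, the integral $\oint_{O_m}H_0\,d\log z/W$ equals $\pm\nabla A_m$, up to terms in the kernel of $\cP$. Integrating \eqref{Ydot} and the last display over $\sfq\in O_m$ proves the claim.

Let $\mathcal J$ be the Jacobi matrix of $(A,t)$ with respect to $Y$ along the leaf. By the claim, $\mathcal J\cP\mathcal J^T$ has a zero $(A,A)$ block, and its $(A,t)$ block is diagonal with entries $\pm1$. Hence $|\det\mathcal J|^{-1}=|\det\cP|^{1/2}=\prod d_1d_2$, the product being over the modes with $k_1,k_2\neq0$. Up to sign, the two face weights are $\log a_n-\log b_n$ and $\log a_n-\log b_{n+(0,1)}$. So the map $(\log a,\log b)\mapsto Y$ has determinant of modulus $d_2$ on each mode. The volume element on the leaf is therefore $\prod d_1\cdot dA\,dt=L^{L-1}dA\,dt$.

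It remains to bound the multiplicity of the map $(A,t)$. The leaf fixes the boundary values of the Legendre transform of $R$. By (S1) and Alexandrov's uniqueness theorem \cite{Gut}, the areas then determine $R$. This determines the boundary of the amoeba, and hence the curve up to the signs of $z$ and $w$. By (S3) the curve and the angles determine the point of the leaf.
\end{proof}

\subsection{The entropy inequality}
The differential entropy of $\log a_n$ is
\[
\mathsf h(\alpha)=\log\Gamma(\alpha)+\alpha-\alpha\psi(\alpha).
\]
Write $\rho=\det D^2\sigma-\pi^2$, where the Hessian is understood almost everywhere, in the sense of Alexandrov.

\begin{prop}\label{ent}
We have $\rho>0$ almost everywhere, $\log\rho$ is integrable, and
\[
\int_{(0,1)^2}(1+\log\rho)\,ds\ \ge\ \mathsf h(\alpha)+\mathsf h(\beta).
\]
\end{prop}

\begin{proof}
For each $L$ choose $c$ with $|\log c_i|\le1/L$ for which Proposition~\ref{vol} holds. This changes $\log Z_L$ by at most $L$. Let $\sigma_L$ be the Legendre transform of $B\mapsto N^{-1}R(LB)$. By \eqref{mahler} and Proposition~\ref{var}, $\sigma_L\to\sigma$ locally uniformly in $(0,1)^2$, in probability. Monge--Amp\`ere measures are continuous under such convergence \cite{Gut}. So by (S1) the measures $\nu_L=N^{-1}\sum_mA_m\delta_{m/L}$ converge vaguely, in probability, to a deterministic measure $\nu\ge0$. Its absolutely continuous part has density $\rho$.

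Let $d(s)$ be the distance from $s$ to the boundary of the square. With probability tending to one, the $\ell^1$ norm of the log-weights is at most $CN$. Then $|\sigma_L|\le C$ and $|\nabla\sigma_L|\le C/d$, so $\nu_L(d\ge r)\le C/r^2$. Summing over dyadic scales gives $\int_{d<r}d^3\,d\nu_L\le Cr$. Therefore $\int d^3d\nu<\infty$, and $\int q\,d\nu_L\to\int q\,d\nu$ in probability whenever $q=d^3e^{-\theta}$ with $\theta$ bounded and continuous.

Fix such a $q$ and $\eps>0$, and write $\mathsf h=\mathsf h(\alpha)+\mathsf h(\beta)$. With probability at least $\frac12$ the following hold together:
\begin{enumerate}
\item[$\rhd$] the $\ell^1$ norm of $(\log a,\log b)$ is at most $CN$;
\item[$\rhd$] the probability density of $(\log a,\log b)$ at the sampled point is at most $e^{-N(\mathsf h-\eps)}$;
\item[$\rhd$] $\sum_mq(m/L)A_m\le N(\int q\,d\nu+\eps)$.
\end{enumerate}
The second statement is the law of large numbers. The vectors $A\in\R_+^g$ satisfying the third one fill a volume at most $e^{N(\int q\,d\nu+\eps)}\prod_mq(m/L)^{-1}$. The space of leaves has dimension less than $4L$. Proposition~\ref{vol} gives
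\[
\tfrac12\le e^{-N(\mathsf h-\eps)}\,(CN)^{4L}\cdot4L^{L-1}\,e^{N(\int q\,d\nu+\eps)}\prod_mq(m/L)^{-1}.
\]
Letting $L\to\infty$ and then $\eps\to0$, we obtain $\mathsf h\le\int q\,d\nu-\int\log q\,ds$.

By approximation in $L^1(ds+d^3\nu)$, this holds for every bounded Borel function $\theta$. Take $\theta=M$ on a null set carrying the singular part of $\nu$. Elsewhere, let $\theta$ be $\log(d^3\rho)$ truncated to $[-M,M]$. As $M\to\infty$ the contribution of the singular part vanishes. The function $q\rho-\log q$ is integrable for $M=0$ and decreases to $1+\log\rho$. Monotone convergence completes the proof.
\end{proof}

\section{The functions $\Theta$ and $\Psi$}\label{S4}

\subsection{Basic properties}
From now on
\[
J(v)=\sqrt{\pi^2+1/v},\qquad r=|x+i\pi v|,\qquad p=\Theta_x .
\]
The functions corresponding to constant weights are $\Theta^0=\frac1\pi\arctan\frac{x}{\pi v}$, $\Psi^0=\log r$ and $p^0=v/r^2$. Note that $\Theta$ is odd in $x$ and $\Psi$ is even.

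\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] $\Psi_x=-\Theta_v$ and $\Psi_v=J^2\Theta_x$. In particular $\Theta_{vv}+J^2\Theta_{xx}=0$.
\item[(b)] The diffusion with generator $\frac12(\partial_v^2+J^2\partial_x^2)$ started at $(0,v)$ leaves $\HH$ almost surely, at a point with density $p(\cdot,v)$. This density is decreasing in $|x|$. Its Fourier transform at $k>0$ is
\begin{equation}\label{phi}
\varphi_k(v)=\int_0^\infty\exp\big(-t-\pi kv\coth(\pi t/k)\big)\,dt,
\end{equation}
and $\varphi_k''=k^2J^2\varphi_k$.
\item[(c)] For $x\ne0$ both functions extend analytically to $v=0$, with $\Psi(x,0)=\psi(|x|)$ and $\Theta=\frac12\operatorname{sgn}x-v\tau(x)+O(v^2)$. For $x>0$ and all $v$ we have $0\le\frac12-\Theta\le v\psi'(x)$.
\item[(d)] As $r\to\infty$ we have $\Theta-\Theta^0=O(v/r^2)$ and $p-p^0=O(v/r^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $c=\coth\pi u$ and $E=u+\pi vc-ix$. Then
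\begin{equation}\label{key}
\pi^2c^2=J^2-E_u/v .
\end{equation}
Differentiating \eqref{defTP} gives $\Psi_x=\im\int_0^\infty cE^{-2}du=-\Theta_v$ and $\pi\Theta_x=\re\int_0^\infty E^{-2}du$. It also gives $\pi\Psi_v=\re\int_0^\infty\pi^2c^2E^{-2}du$. Now use \eqref{key} and $\int_0^\infty E_uE^{-2}du=0$.

(b) We have $E^{-2}=\int_0^\infty ke^{-kE}dk$. Hence $p=\frac1\pi\int_0^\infty\cos(kx)\varphi_k\,dk$ with $\varphi_k=k\int_0^\infty e^{-k(u+\pi vc)}du$, which is \eqref{phi}. The differential equation follows from \eqref{key}. Since $\varphi_k$ is bounded and $\varphi_k(0)=1$, the Feynman--Kac formula gives $\varphi_k(v)=\E e^{-k^2T/2}$. Here $T$ is the integral of $J^2$ along a Brownian motion started at $v$ and killed at $0$. It is finite because $\varphi_k\to1$ as $k\to0$. The exit point of the diffusion is a centered Gaussian variable with random variance $T$, which proves (b).

(c) Let $x\ge0$. We have $\Theta=\frac1{2\pi i}\,\mathrm{p.v.}\!\int_\R du/E$. For $u=iy$ we get $E=i(y-\pi v\cot\pi y-x)$. The function $y-\pi v\cot\pi y$ preserves the upper half-plane, so the zeros of $E$ correspond to real $y$. The negative ones are $y=x-\xi_n$ with $n\ge0$, where $\xi_n>0$ solves
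\[
\xi_n-\tfrac1\pi\arctan(\pi v/\xi_n)=x+n .
\]
Put $D_n=v+\pi^2v^2+\xi_n^2$. Then $\partial_x\xi_n=1-v/D_n$ and $\partial_v\xi_n=\xi_n/D_n$, and the residue of $1/E$ is $v/D_n$. Closing the contour in the lower half-plane gives the first of the formulas
\begin{equation}\label{series}
\frac12-\Theta=\sum_{n\ge0}\frac v{D_n},\qquad\Psi=-\gamma+\sum_{n\ge0}\Big(\frac1{n+1}-\frac{\xi_n}{D_n}\Big),
\end{equation}
where $\gamma$ is Euler's constant. The two sides of the second formula have the same $x$-derivative by (a), and both are $\log x+o(1)$ as $x\to\infty$. For $x>0$ the series are analytic near $v=0$, where $\xi_n=x+n$. Also $D_n\ge(x+n)^2$. This proves (c).

(d) We have $\xi_n=x+n+O(1)$. Compare the first series in \eqref{series}, and its $x$-derivative, with $\frac12-\Theta^0=\int_x^\infty v(\xi^2+\pi^2v^2)^{-1}d\xi$ and its $x$-derivative. With $r_n=|x+n+i\pi v|$, the errors in the $n$-th terms are $O(v/r_n^3)$ and $O(v/r_n^4)$.
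\end{proof}

Part (b) shows that $s=\sum_j\omega_je_j$. Write $y^\perp=(-y_2,y_1)$ and $y\wedge y'=y_1y_2'-y_2y_1'$. Part (a) gives
\begin{equation}\label{CR}
B_x=s_v^\perp,\qquad B_v=-J^2s_x^\perp,\qquad s_{vv}+J^2s_{xx}=0 .
\end{equation}

\subsection{Critical points}
The next lemma is the argument of Rad\'o, Kneser and Choquet, applied to our diffusion.

\begin{lemma}\label{crit}
Let $P=\sum_jl_j\omega_j$, where the numbers $l_j$ are not all equal.
\begin{enumerate}
\item[(a)] Every component of $\{P>c\}$ contains a neighbourhood in $\HH$ of some interval $I_j$ with $l_j>c$. The same holds with both inequalities reversed.
\item[(b)] The function $P$ has at most one critical point, and it is non-degenerate. If it exists, the critical value $c$ strictly separates $\{l_1,l_3\}$ from $\{l_2,l_4\}$. Moreover, the point lies on a curve from $I_1$ to $I_3$ and on a curve from $I_2$ to $I_4$, with $P>c$ on the rest of one curve and $P<c$ on the rest of the other.
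\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from optional stopping, since the exit law has no atoms. At a critical point, the leading Taylor term of $P-c$ is a harmonic polynomial of some degree $n\ge2$, after a linear change of variables. So there are $2n$ sectors of alternating signs. They belong to distinct components of $\{P\ne c\}$, since otherwise a loop would cut one component off from the boundary. By (a), $n=2$ and the signs of $l_j-c$ alternate. This also provides the two curves.

Suppose there are two critical points, with values $c\le c'$. Take the curve through the first on which $P\le c$, and the curve through the second on which $P\ge c'$. They must meet, and they can meet only at a point equal to both critical points.
\end{proof}

For $v>0$ let
\[
M_\alpha(v)=\frac1\pi\int_0^\infty\frac{\sin k\alpha}{k}\,\varphi_k(v)^2\,dk,\qquad M=M_\alpha+M_\beta,\qquad\Delta=s_v\wedge s_x .
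\]
Define $M_\alpha^0$ and $M^0$ in the same way, with $e^{-\pi kv}$ in place of $\varphi_k(v)$.

\begin{lemma}\label{diffeo}
The map $s$ is a diffeomorphism of $\HH$ onto $(0,1)^2$, and $\Delta>0$. The image of $\{v>t\}$ has area $M(t)$.
\end{lemma}

\begin{proof}
For a non-zero linear combination of $s_1$ and $s_2$ we have $l_1+l_3=l_2+l_4$. By Lemma~\ref{crit} it has no critical point, so $\Delta\ne0$. As $v\to0$ with $x$ bounded, the exit law concentrates on at most two adjacent intervals. As $r\to\infty$ we have $s_1\to0$ by Lemma~\ref{basic}(d). So $s$ is a proper local diffeomorphism into a simply connected set, and hence a diffeomorphism onto it.

By Plancherel's formula, $M=\int s_1p\,dx=-\int s_1\partial_xs_2\,dx$. Differentiating and integrating by parts gives $-M'=\int\Delta\,dx$. Since $M(0+)=1$ and $M(\infty)=0$, the remaining claims follow.
\end{proof}

\subsection{An integral identity}

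\begin{lemma}\label{ident}
The following integrals converge absolutely, and
\[
\int_0^\infty\big(M_\alpha-\tfrac12\mathbf 1_{v<1}\big)\frac{dv}v+2\pi^2\int_0^\infty(M_\alpha-M_\alpha^0)\,dv=\alpha\log\alpha-\alpha-\log\Gamma(\alpha)-\tfrac12 .
\]
\end{lemma}

\begin{proof}
The bounded solution of $\varphi''=(\lambda^2+q/v)\varphi$ with $\varphi(0)=1$ is the Whittaker function $\Gamma(1+\kappa)W_{-\kappa,1/2}(2\lambda v)$, where $\kappa=q/2\lambda$. Its expansion at the origin \cite[13.2.9]{DLMF} gives
\[
\varphi'(v)=q\big(\log(2\lambda v)+\psi(1+\kappa)+2\gamma\big)-\lambda+O(v\log v),
\]
and may be differentiated in $\lambda$ and $q$. If $\partial$ denotes either derivative, then $(\varphi\,\partial\varphi'-\varphi'\,\partial\varphi)'=\varphi^2\,\partial(\lambda^2+q/v)$. Integrate this over $(\eps,\infty)$ and let $\eps\to0$. For $\lambda=\pi k$, $q=k^2$ and $\kappa=k/2\pi$ we obtain
\begin{align*}
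\int_0^\infty(\varphi_k^2-\mathbf 1_{v<1})\frac{dv}v&=-\log2\pi k-2\gamma-\psi(1+\kappa)-\kappa\psi'(1+\kappa),\\
2\pi^2\int_0^\infty(\varphi_k^2-e^{-2\pi kv})\,dv&=\kappa\psi'(1+\kappa)-1 .
\end{align*}
Add these identities, multiply by $e^{-\eta k}\sin(k\alpha)/\pi k$, integrate in $k$, and let $\eta\to0$. On the right-hand side we use the formulas
\[
\frac1\pi\int_0^\infty\frac{\sin k\alpha}k\,dk=\frac12,\qquad\frac1\pi\int_0^\infty\frac{\sin k\alpha}k\log k\,dk=-\frac{\gamma+\log\alpha}2,
\]
\[
\frac1\pi\int_0^\infty\frac{\sin k\alpha}k\big(\psi(1+\kappa)+\gamma\big)dk=\int_0^\infty\frac{\frac12-\{t\}}{t+\alpha}\,dt=\log\Gamma(\alpha)-(\alpha-\tfrac12)\log\alpha+\alpha-\tfrac12\log2\pi .
\]
The last line follows from $\psi(1+\kappa)+\gamma=\sum_{n\ge1}\kappa/(n(n+\kappa))$, the Fourier series of the sawtooth function, and Stirling's formula with remainder. The result is the stated value.

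On the left-hand side, $M_\alpha(v)$ is replaced by $\frac12\mathbb P(|Y+\eta\,\mathsf C|<\alpha)$. Here $\mathsf C$ is a standard Cauchy variable, and $Y$ is a sum of two independent variables with density $p(\cdot,v)$. Uniformly in $\eta$, this quantity differs from its value at $v=0$ by $O(\E\min(1,|Y|))$, which is $O(\sqrt v)$ by Lemma~\ref{basic}(c). Formula \eqref{phi} and $1\le\coth y\le1+1/y$ give $0\le e^{-\pi kv}-\varphi_k\le Ck\sqrt v\,e^{-\pi kv}$. So both integrands are $O(v^{-3/2})$ at infinity, uniformly in $\eta$, and dominated convergence applies.
\end{proof}

\section{The surface tension and the proof of Theorem~\ref{main}}\label{S5}

\subsection{Averages along horizontal lines}
By Lemma~\ref{diffeo} we may regard $x$ and $v$ as functions on $(0,1)^2$. Define a positive definite matrix and a positive measure on the open square by
\[
\cA=\frac{s_v\otimes s_v+J^2s_x\otimes s_x}{\Delta},\qquad\mu=\operatorname{tr}(\cA\,D^2\sigma),
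\]
where $D^2\sigma$ is now the distributional Hessian. We have $\det\cA=J^2$. By \eqref{CR}, the Jacobi matrix of $B$ with respect to $s$ is
\begin{equation}\label{DB}
\partial B/\partial s=J^2\cA^{-1}.
\end{equation}

\begin{lemma}\label{energy}
As $R\to\infty$,
\[
\int\min(v,R)\,d\mu\le\alpha\big(\log\alpha-\psi(\alpha)\big)+\beta\big(\log\beta-\psi(\beta)\big)+2\pi^2\int_0^RM^0(v)\,dv+o(1).
\]
\end{lemma}

\begin{proof}
Put $U(x,v)=\sigma(s(x,v))$ and $\cE(v)=\int_\R U\,dx$. For bounded $v$ we have $s_1\le C/(1+x^2)$. So by \eqref{ann} the integral converges and is continuous in $v$, and by \eqref{bv},
\[
\cE(0+)=-\alpha\psi(\alpha)-\beta\psi(\beta).
\]

The map $s$ solves the equation in \eqref{CR}. By the chain rule, applied after mollifying $\sigma$, the distribution $U_{vv}+J^2U_{xx}$ is the pull-back of $\mu$. Test it against $\zeta(v)\chi(x/n)$, where $\chi$ is a cutoff, and let $n\to\infty$. The term with $U_{xx}$ disappears, so $\cE''$ is the image of $\mu$ under $v$. In particular $\cE$ is convex. It is bounded above by $C\int s_1dx=C(\alpha+\beta)$, so it is non-increasing. Therefore
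\begin{equation}\label{E1}
\int\min(v,R)\,d\mu=\cE(0+)-\cE(R)+R\,\cE'(\infty)\le\cE(0+)-\cE(R).
\end{equation}

Define $s^0$ and $B^0$ by \eqref{defsB}, with $\Theta^0,\Psi^0$ in place of $\Theta,\Psi$. For constant weights it is known that $\nabla\sigma^0(s^0)=B^0$, see \cite{CKP,KOS}. Indeed, the spectral curve $1+w-\beta z+\alpha zw=0$ is parametrized by $z=1/\zeta$, $w=(\beta-\zeta)/(\zeta+\alpha)$ with $\zeta=x+i\pi v$.

Repeat the computation above for $\cE^0(v)=\int\sigma^0(s^0)\,dx$, with $\pi$ in place of $J$. The analogue of $\mu$ is $2\pi^2ds$ by \eqref{DB}. Also $(\cE^0)'(\infty)=0$, since $|\cE^0(R)|=O(R^{1/4})$ by \eqref{ann}. Hence
\begin{equation}\label{E2}
\cE^0(R)=-\alpha\log\alpha-\beta\log\beta-2\pi^2\int_0^RM^0(v)\,dv .
\end{equation}

Finally, $\sigma(s)\ge\sigma^0(s)\ge\sigma^0(s^0)+B^0\cdot(s-s^0)$. On the line $v=R$ we have $B^0_1=O(\log r)$ and $B_2^0=O(1/r)$. By Lemma~\ref{basic}(d), we also have $s_1-s_1^0=O(R/r^3)$ and $s_2-s_2^0=O(R/r^2)$. So $\cE(R)\ge\cE^0(R)-O(R^{-1}\log R)$. Combine this with \eqref{E1} and \eqref{E2}.
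\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $\mathsf g=\sqrt{\pi^2+\rho}$ be the square root of $\det D^2\sigma$. The inequality of arithmetic and geometric means gives $\mu\ge2J\mathsf g\,ds$. The function $y\mapsto\log(y^2-\pi^2)$ is strictly concave on $(\pi,\infty)$. At $y=J$ it has value $-\log v$ and derivative $2vJ$. Therefore $\log(v\rho)\le2vJ(\mathsf g-J)$, and the measure
\[
\delta=v\mu-\big(2vJ^2+\log(v\rho)\big)\,ds
\]
is non-negative. We show that it vanishes.

Let $\chi_R=\min(1,R/v)$, which increases to $1$. By Lemma~\ref{diffeo},
\[
\int\chi_R\cdot2vJ^2\,ds=2\pi^2\int_0^RM\,dv+2+o(1),\qquad\int\log v\,ds=\int_0^\infty(M-\mathbf 1_{v<1})\frac{dv}v .
\]
The function $\log(v\rho)$ is integrable, by Proposition~\ref{ent} and Lemma~\ref{ident}. Use Lemma~\ref{energy} and Proposition~\ref{ent} to bound $\int\chi_R\,d\delta$, and let $R\to\infty$. The total mass of $\delta$ is then at most
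\[
\sum_{\theta=\alpha,\beta}\Big[\theta\log\theta-\theta\psi(\theta)-2\pi^2\int_0^\infty(M_\theta-M_\theta^0)\,dv-\int_0^\infty\big(M_\theta-\tfrac12\mathbf 1_{v<1}\big)\frac{dv}v-\frac12-\mathsf h(\theta)\Big].
\]
By Lemma~\ref{ident} each bracket equals $\log\Gamma(\theta)+\theta-\theta\psi(\theta)-\mathsf h(\theta)=0$.

So $\delta=0$, and both inequalities above are equalities. Thus $D^2\sigma$ has no singular part, it is proportional to $\cA^{-1}$, and its determinant is $J^2$. By \eqref{DB} we conclude that $\nabla\sigma-B$ is constant.

To find the constant, let $s$ tend to an interior point of the side $s_1=1$. Since $\sigma$ is convex, continuous and linear on this side, $\partial_2\sigma$ tends to $\sigma(e_2)-\sigma(e_3)=\psi(\beta)-\psi(\alpha)$. Meanwhile $(x,v)\to(0,0)$, so $B_2$ has the same limit by Lemma~\ref{basic}(c). Similarly, at the side $s_2=1$ we have $(x,v)\to(-\alpha,0)$, and both $\partial_1\sigma$ and $B_1$ tend to $-\psi(\alpha)$. The constant is therefore zero. \qed

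\subsection{Proof of Corollary~\ref{cor}}
We need the following lemma here and in the next section.

\begin{lemma}\label{desc}
A non-zero function $c_1\tau(x+\alpha)+c_2\tau(x)+c_3\tau(x-\beta)$ has at most two zeros in each $I_j$, counted with multiplicity. If $c_1+c_3=0$, it has at most one.
\end{lemma}

\begin{proof}
We have $\psi'(y)=\int_0^\infty e^{-ty}\,t(1-e^{-t})^{-1}dt$. So on $I_4$ the function is a Laplace transform $\int e^{-tx}m(t)\,dt$, where $m$ is supported on $t>0$ and has the sign of $c_1e^{-\alpha t}+c_2+c_3e^{\beta t}$. On $I_3$ it is a two-sided Laplace transform, where $m$ has the sign of $-c_3$ for $t<0$ and of $c_1e^{-\alpha t}+c_2$ for $t>0$. In both cases $m$ changes sign at most twice, and at most once if $c_1+c_3=0$. Apply Descartes' rule for Laplace transforms \cite[Part V]{PS}. The intervals $I_1$ and $I_2$ are symmetric.
\end{proof}

Analyticity and the determinant follow from Theorem~\ref{main} and \eqref{DB}. Let $x\in I_j$. By Lemma~\ref{basic}(c),
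\[
s(x,v)=e_j+v\,y(x)+O(v^2),\qquad y(x)=\big(\tau(x-\beta)-\tau(x+\alpha),\ \tau(x)\big).
\]
Subdifferentials are closed, so $B(x,0)\in\partial\sigma(e_j)$. Let $f_j(B)=f(B)-e_j\cdot B+\sigma(e_j)$. This convex function vanishes on $\partial\sigma(e_j)$, and its gradient at $B(x,v)$ is $s(x,v)-e_j$.

By \eqref{CR}, $s_v\cdot B_v=J^2\Delta$, which tends to $y\wedge y'$ as $v\to0$. This limit is non-zero by the second part of Lemma~\ref{desc}. Hence $f_j(B(x,v))$ is comparable to $v^2$. The distance from $B(x,v)$ to $\partial\sigma(e_j)$ is $O(v)$. By convexity it is at least $f_j/|\nabla f_j|\ge cv$. \qed

\section{The Aztec diamond and the proof of Theorem~\ref{aztec}}\label{S6}

In terms of $\Theta$,
\[
P_X=\tfrac12(1-X_2)+X_1\Theta(x,v)-(1-X_2)\Theta(x+\alpha,v)-X_2\Theta(x-\beta,v).
\]
Define the conjugate function
\[
Q_X=X_1\Psi(x,v)-(1-X_2)\Psi(x+\alpha,v)-X_2\Psi(x-\beta,v).
\]
By Lemma~\ref{basic}(a), $P_X$ and $Q_X$ have the same critical points. For fixed $(x,v)$ both are affine in $X$. The first has slope $s(x,v)$, and the second has gradient $-B(x,v)$. For $x\in I_j$,
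\begin{equation}\label{bdry}
P_X(x,v)=\ell_j(X)-v\,g_X(x)+O(v^2),\qquad\partial_xQ_X(x,0)=g_X(x).
\end{equation}

\subsection{The liquid and frozen regions}
For $X\in(0,1)^2$ we have $\min(\ell_1,\ell_3)>\max(\ell_2,\ell_4)$. Moreover, $(-1)^jg_X<0$ near both ends of $I_j$, locally uniformly in $X$. Inside the open square, define the following sets:
\begin{enumerate}
\item[$\rhd$] $\mathcal F_j$ is the open set where $(-1)^jg_X$ takes a positive value on $I_j$;
\item[$\rhd$] $\Gamma_j$ is the set where $(-1)^jg_X\le0$ on $I_j$, with equality somewhere;
\item[$\rhd$] $\cL'$ is the set where $P_X$ has a critical point, which we denote by $\zeta(X)$.
\end{enumerate}
Then $\Gamma_j$ is the boundary of $\mathcal F_j$ in the open square. The set $\cL$ is the complement of $\bigcup_j(\mathcal F_j\cup\Gamma_j)$. It is open, and it is convex because it is an intersection of half-planes.

By Lemma~\ref{crit}, $\cL'$ is open and $\zeta$ is analytic on it. Since $\Delta\ne0$, every point of $\HH$ is critical for $P_X$ for exactly one $X\in\R^2$. The alternation in Lemma~\ref{crit}(b) forces this $X$ to lie in $(0,1)^2$. So $\zeta$ maps $\cL'$ onto $\HH$.

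\begin{lemma}\label{regions}
We have $\cL'=\cL$. The sets $\mathcal F_j\cup\Gamma_j$ are pairwise disjoint, and each $\Gamma_j$ lies in the closure of $\cL$. If $X\in\cL$ tends to a point $X'\in\Gamma_j$, then $\zeta(X)$ tends to the double zero of $g_{X'}$ in $I_j$.
\end{lemma}

\begin{proof}
Let $X\in\mathcal F_1$. By \eqref{bdry}, the set $\{P_X>\ell_1\}$ reaches $I_1$. By Lemma~\ref{crit}(a) we get $\ell_3>\ell_1$, and there is a curve from $I_1$ to $I_3$ on which $P_X\ge\min(\ell_1,\ell_3)$. The case of $\mathcal F_3$ is symmetric. For $X\in\mathcal F_2\cup\mathcal F_4$ there is likewise a curve from $I_2$ to $I_4$ on which $P_X\le\max(\ell_2,\ell_4)$.

Any curve from $I_1$ to $I_3$ meets any curve from $I_2$ to $I_4$. Together with Lemma~\ref{crit}(b), this shows that $\mathcal F_1,\dots,\mathcal F_4$ and $\cL'$ are pairwise disjoint. As $\cL'$ is open, it also avoids each $\Gamma_j$. Hence $\cL'\subset\cL$.

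Next we show that $\zeta(X)$ stays away from the points $-\alpha$, $0$, $\beta$ and $\infty$, locally uniformly in $X\in(0,1)^2$. Near the origin, $\partial_xP_X=X_1p(x,v)+O(v)$. For $|x|\le\eps$, Lemma~\ref{basic}(b),(c) gives
\[
p(x,v)\ge p(\eps,v)=(1+o(1))\,|\psi''(\eps)|\,v\qquad\text{as }v\to0 .
\]
So $\partial_xP_X>0$ there if $\eps$ is small. The points $-\alpha$ and $\beta$ are treated in the same way. Near infinity, $\partial_xP_X=(X_1-1+O(1/r))\,v/r^2$ by Lemma~\ref{basic}(d).

Thus, if $X\in\cL'$ tends to a point $X'$ of the open square outside $\cL'$, then $\zeta(X)$ can accumulate only at points of the intervals $I_j$. By \eqref{bdry}, any such point is a double zero of $g_{X'}$. So $\cL'$ is closed in $\cL$. It is also open and non-empty, and $\cL$ is connected, so $\cL'=\cL$.

Fix $X^0\in\cL$. If a point belonged to $\Gamma_i$ and to $\mathcal F_j\cup\Gamma_j$ with $i\ne j$, then moving it slightly away from $X^0$ would put it in $\mathcal F_i\cap\mathcal F_j$, which is empty. Hence the segment from $X^0$ to a point of $\Gamma_j$ lies in $\cL$, apart from its endpoint. The double zero is unique by Lemma~\ref{desc}.
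\end{proof}

So $h^*$ is well defined and continuous. On $\cL$ we have $h^*(X)=P_X(\zeta(X))$. Since $\zeta(X)$ is a critical point, $s[h^*]=s(\zeta(X))$ there. Hence $h^*$ is admissible. By the proof of Lemma~\ref{regions} and by Lemma~\ref{crit}(b), it lies between $\max(\ell_2,\ell_4)$ and $\min(\ell_1,\ell_3)$. Therefore it has the Aztec boundary values.

\subsection{Proof of Theorem~\ref{aztec}}
By Proposition~\ref{var}, it remains to show that $h^*$ is the unique minimizer.

For $X\in\mathcal F_j\cup\Gamma_j$ put $\zeta(X)=(x,0)$, where $x$ is the smaller zero of $g_X$ in $I_j$. On $\mathcal F_j$ this zero is simple by Lemma~\ref{desc}. By Lemma~\ref{regions}, $\zeta$ is continuous on the whole open square. Let $\Phi(X)=Q_X(\zeta(X))$. Off the boundary of $\cL$, the point $\zeta(X)$ is critical for $Q_X$ or for $Q_X(\cdot,0)$, so $\nabla\Phi=-B(\zeta(X))$. Thus $\Phi$ is locally Lipschitz. By Theorem~\ref{main} and Corollary~\ref{cor},
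\[
-\nabla\Phi\in\partial\sigma(s[h^*])\qquad\text{almost everywhere.}
\]

Let $h$ be admissible with the Aztec boundary values, and put $u=h-h^*$. The function
\[
T=\sigma(s[h])-\sigma(s[h^*])+\nabla\Phi\cdot\big(s[h]-s[h^*]\big)
\]
is non-negative. Since $D^2\sigma>0$, it is positive wherever $\nabla u\ne0$ in $\cL$. For $\eps>0$ the function $u_\eps=\operatorname{sgn}(u)(|u|-\eps)_+$ has compact support in the open square. So $\int\nabla\Phi\wedge\nabla u_\eps\,dX=0$, which gives
\[
\int_{|u|>\eps}\big(\sigma(s[h])-\sigma(s[h^*])\big)\,dX=\int_{|u|>\eps}T\,dX .
\]
Letting $\eps\to0$ shows that $h^*$ is a minimizer. It also shows that $u$ is constant on $\cL$ if $h$ is another one.

As $\zeta(X)$ approaches a point of $I_j$, we have $h^*-\ell_j\to0$. Since $\ell_2\le h\le\ell_1$, the cases $j=1$ and $j=2$ show that the constant is zero. Hence $u$ vanishes on the boundary of each $\mathcal F_j$, and the average of $s[h]$ over $\mathcal F_j$ is $e_j$. This is an extreme point of $[0,1]^2$, so $s[h]=e_j$ almost everywhere on $\mathcal F_j$. Therefore $h=h^*$.

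Finally, $\partial\cL\cap(0,1)^2=\bigcup_j\Gamma_j$ is the set of points where $g_X$ has a double zero. This is the envelope of the lines $\{X:g_X(x)=0\}$. \qed

\end{document}
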